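\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pt}{\mathbf{p}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Vol}{{\rm Vol}}

\title{Hyperbolic associative submanifolds of the squashed 7-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The 7-sphere carries two homogeneous nearly parallel $G_2$-structures,
the standard one and the squashed one. Their associative submanifolds
are the links of Cayley cones.

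We prove that, for both structures, infinitely many closed hyperbolic
3-manifolds embed as associative submanifolds. Each hyperbolic
two-bridge knot gives an infinite family, and each family contains
infinitely many rational homology spheres. The submanifolds are
obtained by joining many rotated copies of a totally geodesic 3-sphere
by screw dislocations along a great circle link, and closing the
dislocations with solid tori.
\end{abstract}

\section{Introduction}

Let $Y$ be a nearly parallel $G_2$-manifold, so that the cone $C(Y)$
has a torsion-free ${\rm Spin}(7)$-structure. A 3-dimensional
submanifold $X\subset Y$ is associative exactly when $C(X)$ is Cayley.
If $X$ is compact and embedded, then $C(X)$ is a volume minimizing cone
which is smooth away from its vertex. The two basic choices of $Y$ are
the standard $S^7$, whose cone is flat, and the squashed $S^7$, whose
cone has holonomy ${\rm Spin}(7)$ (\cite{FKMS}).

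Lotay \cite{Lotay} asked whether the standard $S^7$ contains associative
submanifolds which do not come from other geometries, and found a
homogeneous one. Ruled examples were studied by Fox \cite{Fox} and Lotay
\cite{Lotay}, and special Legendrian examples of infinitely many
topological types were described by Haskins and Kapouleas \cite{HK}.
In the squashed $S^7$, the examples of Kawai \cite{Kawai} are Hopf lifts
of pseudoholomorphic curves, and he posed the problem of finding others
(\cite[Remark 1.5]{Kawai}). Ball and Madnick \cite{BM} solved it with
ruled examples, which are circle bundles over surfaces of any genus.
All compact examples in the squashed $S^7$ that we have found in the
literature are Seifert fibered, and we have found no hyperbolic example
in either sphere.

In this paper, we show that hyperbolic 3-manifolds do occur. The word
``hyperbolic'' refers to the diffeomorphism type and not to the induced
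metric.

\begin{thm}\label{main}
Let $S^7$ be either the squashed or the standard 7-sphere. Then
infinitely many pairwise non-homeomorphic closed hyperbolic rational
homology 3-spheres admit associative embeddings into $S^7$.

In particular, both $\R^8$ and the cone over the squashed $S^7$ contain
Cayley cones whose links are embedded hyperbolic 3-manifolds.
\end{thm}

The topology of the examples is explicit. Fix integers $p,q$ with
\begin{align}\label{pq}
q\geq 5 \mbox{ odd},\qquad \gcd(p,q)=1,\qquad p\not\equiv\pm1 \pmod q.
\end{align}
These pairs label the hyperbolic two-bridge knots. For example, $(2,5)$
gives the figure-eight knot. Let $v_{p/q}$ be the hyperbolic volume of
the knot complement. Let $B=S^7\cap\R^4\subset\C^4$, and let $K\subset B$
be the link of $q$ great circles defined in Section \ref{sec link}. Its
complement covers the knot complement. Set $N=(B- K)/\{\pm1\}$. This is
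the complement of $q$ lines in $\R P^3$.

\begin{thm}\label{family}
Let $S^7$ be either the squashed or the standard 7-sphere, and let $p,q$
satisfy (\ref{pq}). The cusps of $N$ have meridians $\mu_j$ and
longitudes $\lambda_j$ with the following property. For every
sufficiently large odd $k$, there is a compact connected embedded
associative submanifold $X_k\subset S^7$ such that
\begin{enumerate}
\item $X_k$ is invariant under the free action of
$\Z_k=\langle e^{2\pi i/k}\rangle$, and $X_k/\Z_k$ is the Dehn filling
of $N$ along the slopes $\lambda_j+\frac{k-1}{2}\mu_j$,
\item $X_k$ is hyperbolic, and its hyperbolic volume $\Vol_{\rm hyp}$
and its volume in $S^7$ satisfy
\begin{align*}
\lim_{k\to\infty}\frac{\Vol_{\rm hyp}(X_k)}{k}=q\,v_{p/q},\qquad
\lim_{k\to\infty}\frac{\Vol(X_k)}{k}=\frac{\Vol(B)}{2}.
\end{align*}
\end{enumerate}
\end{thm}

\begin{rem}
The numbers $v_{p/q}$ have a positive lower bound, and $q$ is arbitrarily
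large. Hence the simplicial volume of an embedded associative
submanifold of $S^7$ is not bounded by any constant multiple of its
volume.
\end{rem}

Next, we show that $X_k$ does not come from any of the geometries
mentioned above.

\begin{thm}\label{properties}
The following hold for all sufficiently large odd $k$.
\begin{enumerate}
\item The group of automorphisms of $S^7$ preserving $X_k$ is finite,
and $X_k$ has no foliation by circles.
\item $X_k$ lies in no hyperplane of $\R^8$, and no nonzero constant
2-form on $\R^8$ restricts to zero on the cone over $X_k$.
\item If $k$ is prime, $X_k$ is a rational homology sphere.
\end{enumerate}
\end{thm}

\begin{rem}
By the first statement, $X_k$ is neither ruled nor a Hopf lift. By the
second, it is neither contained in a great $S^6$ nor Legendrian for any
linear complex structure on $\R^8$. Theorem \ref{main} follows from
Theorems \ref{family} and \ref{properties} by Mostow rigidity.
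\end{rem}

The construction is as follows. The spheres $e^{i\theta}B$ are
associative. We let $\theta$ be a multivalued function on $B- K$ which
increases by $2\pi/k$ around each component of $K$. This joins the
spheres $e^{2\pi il/k}B$ into a single spiral staircase. Near $K$, the
staircase looks like the product of a line and the complex curve
$\{x=e^y\}$. The second end of this curve points along a totally geodesic
associative 3-sphere, and we continue it by a solid torus in that sphere.
The boundary of a meridian disc winds about $k/2$ times around $K$,
which is why the result is hyperbolic. A finite symmetry group removes
all obstructions to perturbing it to an associative submanifold.

\begin{rem}
Several ingredients come from earlier work. The links $K$ are those of
Walsh \cite{Walsh}. The exponential curve is familiar in physics, where
it describes a string ending on a membrane (\cite{CM}, \cite{Gibbons}).
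Multivalued infinitesimal deformations of calibrated submanifolds were
studied by Donaldson \cite{Donaldson} and He \cite{He} in the two-valued
case, and Taubes and Wu \cite{TW} used symmetry to hold a branching set
in place. The use of a large finite symmetry group in gluing follows
Kapouleas and Yang \cite{KY}. The blow-up argument for the linear
estimate is standard; see \cite{Bera} for gluing of associative
submanifolds at points. One dimension lower, special Legendrian surfaces
of high genus in $S^5$ were constructed in \cite{HK0}, and embedded ones
in \cite{HPO}. The only spectral information we need about the squashed
$S^7$ is a computation of Kawai \cite{Kawai}.
\end{rem}

The sections are arranged as follows. Section 2 collects what we use
from $G_2$ geometry. Section 3 introduces the link, its symmetries and
adapted coordinates. In Section 4, we find a multivalued infinitesimal
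deformation of $B$, and in Section 5 we use it to build approximate
solutions. In Section 6, we perturb them to associative submanifolds. In
Section 7, we determine their topology and prove Theorems \ref{family}
and \ref{properties}.

\section{Preliminaries}

\subsection{The associative equation}

Let $(Y,\varphi,g)$ be a 7-manifold with a $G_2$-structure. Define the
cross product and the associator by
\begin{align*}
g(u\times v,\cdot)=\varphi(u,v,\cdot),\qquad
g(\chi(u,v,w),\cdot)=*\varphi(u,v,w,\cdot).
\end{align*}
For an oriented 3-plane $P$, let $\chi(P)$ be the value of $\chi$ on an
oriented orthonormal basis. It is orthogonal to $P$. It vanishes if and
only if $P$ is associative for one of its two orientations (\cite{HL}).
A 3-dimensional component of the fixed set of an automorphism is
associative, since its tangent spaces are closed under $\times$.

Let $A\subset Y$ be an oriented 3-dimensional submanifold with normal
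bundle $\nu$. For a section $V$ of $\nu$, apply $\chi$ to the tangent
plane of the graph of $V$ at $\exp_\pt V(\pt)$, transport the result back
to $\pt$ along the geodesic, and project it to $\nu_\pt$. Denote the
result by $F_A(V)(\pt)$. This is a smooth function of the 1-jet of $V$.
When the tangent planes of the graph are close to those of $A$, the graph
is associative, suitably oriented, if and only if $F_A(V)=0$.

\begin{prop}[\cite{McLean}, {\cite[Section 3]{Kawai2}}]\label{linearization}
Suppose that $A$ is associative, and set
$D=\sum_{i=1}^3e_i\times\nabla^\perp_{e_i}$ for an orthonormal frame
$\{e_i\}$ of $A$. Up to a universal sign, the linearization of $F_A$ at
$0$ is $\cD=D+1$ if $d\varphi=4*\varphi$, and $D$ if $Y=\R^7$. These
operators are elliptic and formally self-adjoint. Their kernels consist
of Jacobi fields of the minimal submanifold $A$.
\end{prop}

We absorb the sign into $F_A$. On an associative plane in $\R^7$, we have
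$D^2=-\sum\partial_i^2$.

Write $\R^7=\R\oplus\C^3$, where $s$ is the coordinate on $\R$ and the
complex structure is $\partial_s\times$. A product $\R\times\Sigma$ is
associative if and only if $\Sigma$ is a complex curve. In this case,
\begin{align}\label{product}
D\psi=\partial_s\times\frac{\partial\psi}{\partial s}+D_\Sigma\psi,
\end{align}
where $D_\Sigma$ differentiates along $\Sigma$. The kernel of $D_\Sigma$
consists of the holomorphic sections of $T\C^3/T\Sigma$. If
$\Sigma\subset\C^2\times\{0\}$, its normal bundle is the sum of two
parallel complex line bundles $\nu_1\oplus\C$. The first term of
(\ref{product}) preserves these summands. The second exchanges them,
because the cross product of two orthogonal complex lines is the third.

\begin{lem}\label{removable}
Let $A$ be associative and let $\psi,f\in L^2_{\rm loc}(A,\nu)$. If
$\cD\psi=f$ off a smooth curve, then $\cD\psi=f$ on $A$ as distributions.
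The same holds for $D$.
\end{lem}

\begin{proof}
Test the equation using cutoffs $\beta_\epsilon$ which vanish near the
curve, equal $1$ outside its $\epsilon$-neighborhood, and satisfy
$|d\beta_\epsilon|\leq C/\epsilon$. The norms
$\|d\beta_\epsilon\|_{L^2}$ are locally bounded, so
$\int|d\beta_\epsilon||\psi|\to0$ on compact sets.
\end{proof}

\subsection{Two nearly parallel $G_2$-structures on $S^7$}

We use the conventions of \cite[Section 4]{Kawai}. Let $R(\theta)$ be the
rotation of $\R^2$ by $\theta$, and set
$J={\rm diag}(R(\pi/2),R(\pi/2))$. On $\C^4$, we have the complex
structures $I_1=i$, $I_2:u\mapsto J\overline u$ and $I_3=I_1I_2$, with
K\"ahler forms $\omega_1,\omega_2,\omega_3$. They generate an action of
$\Sp(1)$ which commutes with
$\Sp(2)=\{A\in{\rm U}(4);\ {}^t\!AJA=J\}$.

The squashed metric on $S^7$ is $9/25$ times the round metric along the
$\Sp(1)$-orbits, and $9/5$ times the round metric orthogonally to them.
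Its nearly parallel $G_2$-structure has automorphism group
$\Sp(1)\Sp(2)$ (\cite{FKMS}, \cite[Section 4.2]{Kawai}). We realize the
standard structure by the Cayley form
$\frac12(-\omega_1^2+\omega_2^2+\omega_3^2)$ (\cite[Lemma 2.21]{BH}).
Then both structures are preserved by the group $G$ generated by
\begin{align*}
{\rm U}(1)=\{e^{i\theta}\},\qquad I_2,\qquad \Sp(2).
\end{align*}
In particular, they are preserved by the complex conjugation
$c=-J\circ I_2$.

From now on, $(\varphi,g)$ is either of the two structures. The Killing
field $W(u)=iu$ has constant length $\kappa$, which is $3/5$ or $1$.

\begin{lem}\label{jacobi}
The sphere $B=S^7\cap\R^4$ is associative, and its normal spaces are
$\nu_b=i\R^4$. Every solution of $\cD\psi=0$ on $B$ has the form
$\psi(b)=iSb$ for a real $4\times4$ matrix $S$.
\end{lem}

\begin{proof}
The sphere $B$ is the fixed set of $c$, which gives the first statement.
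In the standard $S^7$, every Jacobi field of a great sphere is linear.
In the squashed $S^7$, the sphere $B$ is congruent to
$L_2=\{z_2=z_4=0\}$. Indeed, each is the fixed set of a pair of square
roots of $-1$ in $\Sp(1)\times\Sp(2)$, and all such pairs are conjugate.
Kawai \cite[Section 7.3]{Kawai} showed that $\ker\cD$ on $L_2$ is
8-dimensional and consists of the normal components of the vector fields
generated by $\Sp(1)\Sp(2)$. These are linear.
\end{proof}

\section{Great circle links}\label{sec link}

\subsection{The link and its symmetries}

Fix $p,q$ as in (\ref{pq}). Consider the real matrices
\begin{align*}
a&={\rm diag}(R(2\pi/q),R(2\pi p/q)),\\
r&={\rm diag}(1,-1,1,-1),\qquad m={\rm diag}(1,1,-1,-1).
\end{align*}
Since $a,ir,m\in\Sp(2)$, all three belong to $G$. We have $rar=a^{-1}$,
and $m$ commutes with $a$ and $r$. For $j\in\Z/q$, let $P_j\subset S^7$
be the fixed set of $r_j=a^jra^{-j}$. It is an associative 3-sphere
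invariant under ${\rm U}(1)$. If $j\neq l$, then $r_jr_l=a^{2(j-l)}$ has
no fixed point, so $P_j\cap P_l=\emptyset$. Set
\begin{align*}
K_j=P_j\cap B,\qquad K=\bigcup_jK_j,\qquad N=(B- K)/\{\pm1\}.
\end{align*}

\begin{lem}\label{cusped}
The manifold $N$ is hyperbolic, with $q$ cusps and volume $q\,v_{p/q}$.
\end{lem}

\begin{proof}
The link $K$ is the link $\mathbf D_{p/q}$ of \cite[Lemma 4]{Walsh}. The
dihedral group $\langle a,r\rangle$ of order $2q$ acts freely on $B- K$,
and the quotient is the complement of the two-bridge knot $p/q$. By
(\ref{pq}), this is not a torus knot, so it is hyperbolic
(\cite{Menasco}). Thus $N$ is a Haken manifold with a hyperbolic double
cover of volume $2q\,v_{p/q}$. Hence it is hyperbolic (\cite{Thurston}).
\end{proof}

Let $\Gamma=\langle a,r,-1,cm\rangle\subset G$. This finite group
preserves $B$ and $K$. The element $cm$ sends $W$ to $-W$, and the other
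generators preserve $W$.

\begin{lem}\label{nokernel}
Every $\Gamma$-invariant solution of $\cD\psi=0$ on $B$ is zero.
\end{lem}

\begin{proof}
Write $\psi(b)=iSb$ by Lemma \ref{jacobi}. Then $S$ commutes with $a$ and
$r$. By (\ref{pq}), the two blocks of $\R^4$ are inequivalent absolutely
irreducible representations of $\langle a,r\rangle$. Hence $S$ is a real
scalar on each block, and commutes with $m$. Invariance under $cm$ means
that $S=-mSm$, so $S=0$.
\end{proof}

\subsection{Adapted coordinates}\label{sec coord}

The field $W$ is normal to $B$. Let $\nu'\subset\nu$ be its orthogonal
complement. The map
\begin{align}\label{tube}
(\theta,b,u)\mapsto e^{i\theta}\exp_bu,\qquad
\theta\in\R/2\pi\Z,\quad b\in B,\quad u\in\nu'_b\mbox{ small},
\end{align}
parametrizes a tubular neighborhood of the embedded 4-manifold
$M={\rm U}(1)\cdot B$. The only identification is
$(\theta,b,u)\sim(\theta+\pi,-b,-u)$.

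The simultaneous rotations of the $(z_1,z_3)$-plane and the
$(z_2,z_4)$-plane form a circle $U\subset\Sp(2)$. It commutes with $c$
and $r$, and $K_0$ is one of its orbits. Parametrize $K_0$ by arc length
as $\gamma(s)$, with $\gamma(0)={}^t(1,0,0,0)$, and let $2l$ be its
length. Along $K_0$, we have the orthogonal decomposition
\begin{align*}
TS^7=\R\gamma'\oplus E_x\oplus E_y\oplus E_z,
\end{align*}
where $(c,r)$ acts on $E_x,E_y,E_z$ by the signs $(+,-),(-,+),(-,-)$.
Each of these three spaces is a complex line for $\gamma'\times$, and
$W\in E_y$. Choose $U$-invariant unit sections $n_x,n_y,n_z$ of them,
with $\gamma'\times n_y=W/\kappa$.

Let $(s,x)\in\R\times\C$ be the Fermi coordinates on $B$ about $K_0$
defined by $n_x$. Extend $n_y,n_z,\gamma'\times n_z$ to a frame of $\nu'$
by parallel transport in $\nu'$ along the geodesics normal to $K_0$.
Write $u=\tau n_y+zn_z$ with $\tau\in\R$ and $z\in\C$, and set
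\begin{align*}
y=\tau+i\kappa\theta.
\end{align*}
By (\ref{tube}), $(s,x,y,z)$ are coordinates near the torus
$T_0={\rm U}(1)\cdot K_0$, subject to
\begin{align}\label{ident}
(s,y)\sim(s+2l,y)\sim(s+l,y+i\pi\kappa).
\end{align}
The construction gives the following properties.
\begin{enumerate}[{(C}1{)}]
\item Translations of $s$ and ${\rm Im}\,y$ are automorphisms.
\item The element $r$ acts by $(s,-x,y,-z)$, and $P_0=\{x=z=0\}$. The
element $cm$ acts by
$(-s,\epsilon_1\overline x,\overline y,\epsilon_2\overline z)$ for
constants $\epsilon_1,\epsilon_2$ of modulus one.
\item Along $T_0$, the coordinates are orthonormal and
$\partial_s\times$ is multiplication by $i$. Hence $\varphi$ differs by
$O(|x|+|\tau|+|z|)$ from a flat $G_2$-structure on $\R\oplus\C^3$ as in
Section 2.1.
\end{enumerate}

We have $P_0\cap M=T_0=\{{\rm Im}(\overline z_1z_3)=0\}\cap P_0$. This
torus divides $P_0$ into two ${\rm U}(1)$-invariant solid tori. Let $H_0$
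be the closed one on the side $\tau\leq0$. We transport all these objects
by $a^j$ to obtain $T_j$, $H_j$ and coordinates near $T_j$. The union of
the $H_j$ is $\Gamma$-invariant.

\section{A multivalued infinitesimal deformation}

Since $\cD W=0$, the expression $\cD(\Theta W)=\nabla\Theta\times W$ is
well defined for a function $\Theta$ with values in $\R/2\pi\Z$.

\begin{prop}\label{vortex}
There are a smooth map $\Theta:B- K\to\R/2\pi\Z$ and a smooth
$\Gamma$-invariant section $u$ of $\nu'$ over $B- K$ with the following
properties.
\begin{enumerate}
\item $\Theta\circ a=\Theta$,\ \
$\Theta\circ r=\Theta\circ(-1)=\Theta+\pi$,\ \ $\Theta\circ m=-\Theta$.
\item $\cD(\Theta W+u)=0$.
\item Near $K_0$, write $u=\kappa(u_yn_y+u_zn_z)$. Then
\begin{align*}
u_y+i\Theta=\log x+h(s)+R_1,\qquad u_z=R_2,
\end{align*}
where $h$ is smooth with values in $\C/2\pi i\Z$, and
$|\nabla^nR_1|+|\nabla^nR_2|\leq C_n|x|^{1/2-n}$ for all $n\geq0$.
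\end{enumerate}
\end{prop}

\begin{proof}
Set $\ell(b)=b_2\pm ib_4$, with the sign chosen so that $\ell$ and $x$
wind in the same direction around $K_0$. Define
\begin{align*}
\Theta_0(b)=\arg\prod_{j\in\Z/q}\ell(a^{-j}b).
\end{align*}
Since $q$ is odd, $\ell\circ r=-\ell$ and $\ell\circ m=\overline\ell$,
the function $\Theta_0$ has the symmetries in 1. Thus
$f=-\nabla\Theta_0\times W$ is $\Gamma$-invariant. It is
$O(\dist(\cdot,K)^{-1})$, so it lies in $L^{3/2}$. By averaging and Lemma
\ref{nokernel}, $f$ is orthogonal to $\ker\cD$. Hence $\cD w=f$ has a
$\Gamma$-invariant solution $w\in W^{1,3/2}\subset L^2$, which is smooth
off $K$. Define $\Theta$ and $u$ by
\begin{align*}
\Theta W+u=\Theta_0W+w.
\end{align*}
Then 1 and 2 hold.

We prove 3 over a short interval of $K_0$. There $\Theta_0-\arg x$ has a
bounded single-valued branch. Set
\begin{align*}
\psi_0=(\log|x|)\,n_y+(\arg x)\,W/\kappa,\qquad
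w_1=\kappa^{-1}(\Theta W+u)-\psi_0.
\end{align*}
Then $w_1$ is single-valued and lies in $L^2$. The section
$f_1=-\cD\psi_0$ is single-valued, and its components do not depend on
$s$. In our frame, $\cD$ differs from the flat operator $D$ by
$O(|x|)\nabla+O(1)$. The flat operator annihilates $\psi_0$, because
$y=\log x$ is holomorphic. Therefore
\begin{align*}
|\nabla^nf_1|\leq C_n|x|^{-n}\bigl|\log|x|\bigr|.
\end{align*}
By Lemma \ref{removable}, $\cD w_1=f_1$ holds across $K_0$. Since
$f_1\in L^6$, we obtain $w_1\in W^{1,6}\subset C^{0,1/2}$. By (C1),
$\cD(\partial_sw_1)=0$, so $\partial_sw_1$ is smooth. Hence $w_1(s,0)$ is
smooth in $s$.

The remainder $w_1(s,x)-w_1(s,0)$ is $O(|x|^{1/2})$. Schauder estimates
on balls of radius $|x|/2$ give the stated bounds for its derivatives.
Finally, $u_z$ is odd in $x$ by $r$-invariance. So $w_1(s,0)\in E_y$, and
this defines $h$.
\end{proof}

\section{Approximate solutions}

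\subsection{Construction}

Let $k$ be a large odd integer. Set
\begin{align*}
t=\kappa/k,\qquad \sigma=e^{i\pi/k}r,\qquad
\Gamma_k=\langle a,\sigma,cm\rangle\subset G.
\end{align*}
The finite group $\Gamma_k$ contains $\Z_k=\langle\sigma^2\rangle$. Near
$T_0$, we have
\begin{align}\label{sigma}
\sigma(s,x,y,z)=(s,-x,y+i\pi t,-z).
\end{align}
Constants below may depend on $p$ and $q$, but not on $k$. Fix a smooth
function $\beta:\R\to[0,1]$ with $\beta=0$ on $(-\infty,1]$ and $\beta=1$
on $[2,\infty)$.

\begin{definition}\label{approx}
Let $X_k^\circ$ be the union of the following pieces.
\begin{enumerate}[{(}i{)}]
\item The points $e^{i\theta}\exp_b(u(b)/k)$, where
$k\theta\equiv\Theta(b)$ and $\dist(b,K)\geq2t^{2/3}$.
\item Near each $T_j$, the points with $t^{2/3}\leq|x|\leq2t^{2/3}$ and
\begin{align*}
e^{y/t}=x\exp\bigl(h(s)+\beta(t^{-2/3}|x|)R_1\bigr),\qquad
z=t\,\beta(t^{-2/3}|x|)R_2.
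\end{align*}
\item Near each $T_j$, the points with $|e^{y/t-h(s)}|\leq t^{2/3}$,
$\tau\geq4t\log t$ and
\begin{align*}
x=\beta\Bigl(5-\frac{\tau}{t\log t}\Bigr)e^{y/t-h(s)},\qquad z=0.
\end{align*}
\item The solid tori obtained from the $H_j$ by removing the collars
$\{4t\log t<\tau\leq0\}$.
\end{enumerate}
\end{definition}

The cutoff in (iii) equals $1$ for $\tau\geq3t\log t$, and it vanishes
for $\tau\leq4t\log t$. By Proposition \ref{vortex}, piece (i) is given
near $T_j$ by the equations in (ii) with $\beta=1$. Hence the four pieces
fit together smoothly.

Since $k$ is odd and $\Theta(-b)=\Theta(b)+\pi$, piece (i) is compatible
with the identification in (\ref{tube}). For the same reason,
$e^{h(s+l)}=-e^{h(s)}$, so (ii) and (iii) are compatible with
(\ref{ident}). Piece (i) is $\Gamma_k$-invariant by the first statement
of Proposition \ref{vortex}. The stabilizer of $T_j$ acts as in (C2) and
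(\ref{sigma}), so it preserves $|x|$, $\tau$, and the splitting into
leading term and remainder. Thus $X_k^\circ$ is $\Gamma_k$-invariant.

Define a weight $\rho$ on $X_k^\circ$ by $\rho=t+\dist(b,K)$ inside the
tubular neighborhood (\ref{tube}), and $\rho=t$ outside it. Near $T_j$,
this is $t+|x|$. Set
\begin{align*}
\Sigma=\{(x,y,z)\in\C^3;\ x=e^y,\ z=0\}.
\end{align*}

\begin{lem}\label{geometry}
For large $k$, $X_k^\circ$ is a compact embedded submanifold, and the
following hold.
\begin{enumerate}
\item There is $c_0>0$ such that, in the metric $\rho(\pt)^{-2}g$, the
intrinsic ball $B_\pt$ of radius $c_0$ about any $\pt\in X_k^\circ$ is a
graph over its tangent plane. The derivatives of each order of these
graphs are bounded uniformly in $\pt$ and $k$.
\item Let $\pt_k\in X_k^\circ$ with $k\to\infty$, and rescale $S^7$ about
$\pt_k$ by $1/t$. A subsequence of $X_k^\circ$ converges smoothly on
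compact sets, with multiplicity one, to a properly embedded submanifold
of $\R^7$. The limit is
\begin{enumerate}[{(}a{)}]
\item a union of equally spaced parallel planes if
$\rho(\pt_k)/t\to\infty$,
\item $\R\times\Sigma$ if $\rho(\pt_k)/t$ has a limit in $(1,\infty)$,
\item a single plane if $\rho(\pt_k)/t\to1$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
Consider first the region $\dist(b,K)\geq t$. There $X_k^\circ$ has the
form $\{k\theta\equiv\Theta'(b),\ u=u'(b)\}$ in the parametrization
(\ref{tube}), so it is embedded. Locally, it is a union of
$\Z_k$-translates of one sheet. After multiplication by a constant phase,
this sheet is the graph of a normal field $\psi$ on $B$ with
\begin{align}\label{sheet}
|\psi|\leq Ct|\log t|,\qquad |\nabla^n\psi|\leq C_nt\rho^{-n}\quad(n\geq1).
\end{align}
Here we identify $\theta W+u$ with $e^{i\theta}\exp_bu$. Consecutive
sheets are at distance $2\pi t$ along $W$. This gives 1 in this region,
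and 2(a).

The rest of $X_k^\circ$ is a graph over parts of the disjoint spheres
$P_j$, which meet the tubular neighborhood only in $\{x=z=0\}$. The
graphing function $x$ satisfies $|\nabla^nx|\leq C_nt^{-n}e^{\tau/t}$,
and $e^{\tau/t}\leq Ct$ there. This gives embeddedness, the rest of 1,
and 2(c).

In case (b), let $s_k$ be the $s$-coordinate of $\pt_k$. Substitute
\begin{align}\label{rescale}
s=s_k+ts',\quad x=tx',\quad y=t(y'+\log t+h(s_k)),\quad z=tz',
\end{align}
choosing the branch of $h(s_k)$ so that $y'(\pt_k)$ is bounded. The
equation in (iii) becomes $x'=e^{y'+h(s_k)-h(s_k+ts')}$, which converges
to $x'=e^{y'}$.
\end{proof}

\subsection{The error estimate}

Fix $\alpha\in(0,1)$. For normal fields $f$ and $V$ on $X_k^\circ$, set
\begin{align*}
\|f\|_0&=\sup_\pt\ (\rho(\pt)/t)^{3/2}\,\|f\|_{C^{0,\alpha}(B_\pt)},\\
\|V\|_1&=\sup_\pt\ (\rho(\pt)/t)^{3/2}\,\|V/\rho(\pt)\|_{C^{1,\alpha}(B_\pt)}.
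\end{align*}
Lengths of normal vectors are measured by $g$. Derivatives and H\"older
quotients on $B_\pt$ are measured by $\rho(\pt)^{-2}g$. In particular,
\begin{align}\label{pointwise}
|V|/\rho+|\nabla V|\leq C(t/\rho)^{3/2}\|V\|_1.
\end{align}

\begin{lem}\label{error}
On $X_k^\circ$, we have
$|\chi|+\rho|\nabla\chi|\leq Ct^{1/6}(t/\rho)^{3/2}$, where $\chi$ is
evaluated on the tangent planes.
\end{lem}

\begin{proof}
Piece (iv) is associative.

On pieces (ii) and (iii), we compare the tangent plane with the span of
$\partial_s$ and a tangent line of the complex curve
$x={\rm const}\cdot e^{y/t}$, $z=0$. This span is associative for the
flat structure in (C3). There are four sources of error.
\begin{itemize}
\item The dependence of $h$ on $s$ contributes $O(|x|)=O(t^{2/3})$.
\item The remainders in (ii) contribute $O(t|x|^{-1/2})=O(t^{2/3})$.
\item The cutoff in (iii) contributes $O(t^2)$, because
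$e^{\tau/t}\leq t^3$ where it differs from $1$.
\item The variation of $\varphi$ contributes
$O(|x|+|\tau|+|z|)=O(t^{2/3})$.
\end{itemize}
The same bounds hold after applying $\rho\nabla$. As
$(t/\rho)^{3/2}\geq C^{-1}t^{1/2}$ on these pieces, the estimate follows.

On piece (i), each sheet is, up to a constant phase, the graph of
$\psi=k^{-1}((\Theta-{\rm const})W+u)$. Since $B$ is associative and
$\cD\psi=0$, only terms at least quadratic in $(\psi,\nabla\psi)$ remain.
By (\ref{sheet}),
\begin{align*}
|\chi|+\rho|\nabla\chi|\leq C(t^2|\log t|^2+t^2\rho^{-2}).
\end{align*}
After multiplication by $(\rho/t)^{3/2}$, this is at most
$C(t^{1/2}|\log t|^2+(t/\rho)^{1/2})$. Since $\rho\geq t^{2/3}$ here, it
is at most $Ct^{1/6}$.
\end{proof}

In particular, $\varphi$ restricts to a nowhere vanishing form on
$X_k^\circ$. It defines a $\Gamma_k$-invariant orientation. Set
$F=F_{X_k^\circ}$. This map is $\Gamma_k$-equivariant, and
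\begin{align}\label{F0}
\|F(0)\|_0\leq Ct^{1/6}.
\end{align}

\section{Perturbation to associative submanifolds}

Let $\cL$ be the linearization of $F$ at $0$. The main step is the
following estimate.

\begin{prop}\label{inverse}
For large $k$, $\cL$ is an isomorphism from the $\Gamma_k$-invariant
$C^{1,\alpha}$ normal fields to the $\Gamma_k$-invariant $C^{0,\alpha}$
normal fields. On these spaces, $\|V\|_1\leq C\|\cL V\|_0$.
\end{prop}

We first treat the model $\R\times\Sigma$.

\begin{lem}\label{liouville}
Let $\psi$ be a normal field on $\R\times\Sigma\subset\R^7$ with
$D\psi=0$ and $|\psi|\leq C(1+|x|)^{-1/2}$. If $\psi$ is invariant under
$(s,x,y,z)\mapsto(s,-x,y+i\pi,-z)$, then $\psi=0$.
\end{lem}

\begin{proof}
We claim that $\psi\to0$ uniformly as ${\rm Re}\,y\to-\infty$. Otherwise,
translations in $s$ and $y$ and elliptic estimates give a nonzero bounded
solution $\psi_\infty$ on the plane $\{x=z=0\}$. It is harmonic, and hence
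constant. Invariance gives $\psi_\infty(s,y+i\pi)=-\psi_\infty(s,y)$,
which is a contradiction. Thus $\psi$ tends to zero uniformly at both
ends ${\rm Re}\,y\to\pm\infty$.

Write $\psi=\psi_1+\zeta$ according to the splitting $\nu_1\oplus\C$ of
Section 2.1. The $z$-direction is parallel and orthogonal to the second
fundamental form. Since $\psi$ is a Jacobi field, $\zeta$ is a harmonic
function on $\R\times\Sigma$. Suppose that $\sup|\zeta|>0$. Along a
maximizing sequence, ${\rm Re}\,y$ is bounded. Translating in $s$, and by
$2\pi i\Z$ in $y$, we obtain a harmonic limit whose modulus attains this
supremum and decays at both ends. This contradicts the strong maximum
principle. Hence $\zeta=0$.

The two terms of (\ref{product}), applied to $\psi_1$, lie in different
summands, so both vanish. Thus $\psi_1$ is independent of $s$ and is a
holomorphic section of the normal bundle of $\Sigma$. If
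$(\psi_x,\psi_y)$ are its components in $\C^2$, then
\begin{align*}
A(y)=(dx\wedge dy)(\psi_1,\ e^y\partial_x+\partial_y)=\psi_x-e^y\psi_y
\end{align*}
is an entire function. We have $A(y+i\pi)=-A(y)$, and
\begin{align*}
|A|=(1+|x|^2)^{1/2}|\psi_1|\leq C(1+|x|)^{1/2}.
\end{align*}
So $A$ is an odd holomorphic function of $x\in\C^*$, which is bounded
near $0$ and grows less than linearly at infinity. Hence $A=0$ and
$\psi_1=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
By Lemmas \ref{geometry} and \ref{error}, the rescaled operators on the
balls $B_\pt$ are uniformly elliptic with uniformly bounded coefficients.
The Schauder estimates give
\begin{align*}
\|V\|_1\leq C\bigl(\|\cL V\|_0+t^{-3/2}\sup\rho^{1/2}|V|\bigr).
\end{align*}
Suppose that the desired estimate fails along a sequence $k\to\infty$.
Then there are invariant fields $V_k$ and points $\pt_k$ such that
\begin{align*}
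\sup\rho^{1/2}|V_k|=\rho(\pt_k)^{1/2}|V_k(\pt_k)|=1,\qquad
t^{3/2}\|\cL V_k\|_0\to0.
\end{align*}
Set $\rho_k=\rho(\pt_k)$. In the metric $\rho_k^{-2}g$, the fields
$\rho_k^{1/2}V_k$ are locally bounded in $C^{1,\alpha}$. Their moduli are
at most $(\rho_k/\rho)^{1/2}$, with equality at $\pt_k$. In each case
below, a subsequence therefore converges locally in $C^1$ to a nonzero
solution $\psi$ of the limiting equation. After passing to a subsequence,
one of four cases occurs.

\underline{Case 1}: $\rho_k$ is bounded away from $0$.
No rescaling is needed. For $b$ with $\dist(b,K)\geq2t^{2/3}$, choose
$\theta$ with $k\theta\equiv\Theta(b)$ and set
\begin{align*}
\widehat V_k(b)=e^{-i\theta}\,V_k\bigl(e^{i\theta}\exp_b(u(b)/k)\bigr).
\end{align*}
By $\Z_k$-invariance, this does not depend on $\theta$. A subsequence
converges on compact subsets of $B- K$ to a nonzero normal field $\psi$
with $\cD\psi=0$ and $|\psi|\leq\dist(\cdot,K)^{-1/2}$. It is invariant
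under $-1$ by the identification in (\ref{tube}). It is invariant under
$a$, $r$ and $cm$ because $V_k$ is invariant under $a$, $\sigma$ and
$cm$. By Lemma \ref{removable}, it extends smoothly to $B$. This
contradicts Lemma \ref{nokernel}.

\underline{Case 2}: $\rho_k\to0$ and $\rho_k/t\to\infty$.
Define $\widehat V_k$ in the same way, using the sheets over
$\{\dist(b,K)\geq t\}$. Rescale $B$ by $1/\rho_k$ about the point of $K$
nearest to the base point of $\pt_k$. By (\ref{sheet}), the slopes of the
sheets tend to zero on compact sets away from $K$. The limit $\psi$
solves $D\psi=0$ on $\R^3$ minus a line, and $|\psi|\leq|x|^{-1/2}$,
where $|x|$ is the distance to the line. By Lemma \ref{removable}, $\psi$
is harmonic on $\R^3$. The mean value property on large balls gives
$\psi=0$.

\underline{Case 3}: $\rho_k/t$ has a limit in $(1,\infty)$.
Applying a power of $a$, we may assume that $\pt_k$ is near $T_0$. In the
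coordinates (\ref{rescale}), the limit $\psi$ satisfies the hypotheses of
Lemma \ref{liouville}, by (\ref{sigma}). Hence $\psi=0$.

\underline{Case 4}: $\rho_k/t\to1$.
We may assume that $\pt_k$ is at distance $o(t)$ from $P_0$. By Lemma
\ref{geometry}, the limit is a bounded solution of $D\psi=0$ on a tangent
plane of $P_0$. So it is constant. The map $\sigma$ moves the points of
$P_0$ by $\pi t$ along $W$. After rescaling, it converges to a
translation of the limit plane combined with $-1$ on its normal space.
Hence $\psi=0$.

Every case gives a contradiction, so the estimate holds. Finally, by
Lemma \ref{error}, the principal symbol of $\cL$ is uniformly close to
$\xi\mapsto(\xi\times\cdot)^\perp$, which is skew-adjoint. Hence the
segment from $\cL$ to the formally self-adjoint operator
$\frac12(\cL+\cL^*)$ consists of $\Gamma_k$-equivariant elliptic
operators. So $\cL$ has index zero on invariant fields. Being injective,
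it is surjective.
\end{proof}

\begin{prop}\label{existence}
For all large odd $k$, there is a smooth $\Gamma_k$-invariant normal
field $V$ on $X_k^\circ$ with $\|V\|_1\leq Ct^{1/6}$ whose graph $X_k$ is
an embedded associative submanifold.
\end{prop}

\begin{proof}
Write $F(V)=F(0)+\cL V+Q(V)$. On each rescaled ball $B_\pt$, the map $F$
is a smooth function of the 1-jet of $V/\rho(\pt)$, with uniform bounds
by Lemma \ref{geometry}. Since $\rho\geq t$, we obtain
\begin{align*}
\|Q(V)-Q(V')\|_0\leq C(\|V\|_1+\|V'\|_1)\|V-V'\|_1
\end{align*}
when $\|V\|_1$ and $\|V'\|_1$ are smaller than a fixed constant. By
(\ref{F0}) and Proposition \ref{inverse}, the map
$V\mapsto-\cL^{-1}(F(0)+Q(V))$ is a contraction of a ball of radius
$Ct^{1/6}$ in the space of invariant fields. Its fixed point satisfies
$F(V)=0$ and is smooth by elliptic regularity. Its graph is an immersed
associative submanifold.

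By (\ref{pointwise}), $|V|/t+|\nabla V|\leq Ct^{1/6}$. Suppose that the
graph map fails to be injective along a sequence $k\to\infty$. Then it
identifies two distinct points of $X_k^\circ$ at distance $o(t)$ in
$S^7$. Rescale by $1/t$ about one of them. By Lemma \ref{geometry}, the
submanifolds converge with multiplicity one to a properly embedded limit,
and the graph maps converge in $C^1$ to its inclusion. They are therefore
injective on a fixed ambient ball for large $k$, which is a
contradiction.
\end{proof}

\section{Topology and geometry of the examples}

\subsection{Dehn filling}

\begin{proof}[Proof of Theorem \ref{family}]
The submanifold $X_k$ of Proposition \ref{existence} is
$\Z_k$-equivariantly diffeomorphic to $X_k^\circ$. The projection to $b$
identifies the quotient of pieces (i) and (ii) by $\Z_k$ with the compact
core $\{\dist(b,K)\geq t^{2/3}\}/\{\pm1\}$ of $N$. Going once around a
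meridian $\mu_j$ changes $\theta$ by $\pm2\pi/k$, so the $k$-fold cover
is connected.

Near $T_0$, pieces (iii) and (iv) form a graph over a solid torus
obtained from $H_0$ by removing a ${\rm U}(1)$-invariant collar. The
Hopf fibration gives $H_0\cong D^2\times S^1$, with $\Z_k$ rotating the
second factor. Hence the quotient is again a solid torus, with the same
meridian disc, and $X_k/\Z_k$ is a Dehn filling of $N$.

We compute the slope. For a suitable sign, the function $z_1\mp iz_3$ has
no zero on $H_0$, and $\{z_1\mp iz_3>0\}$ is a meridian disc. Its
boundary in $T_0$ is the curve
\begin{align*}
\theta=\pm\pi s/l,\qquad 0\leq s\leq l,
\end{align*}
which is closed by (\ref{ident}). By Definition \ref{approx}, the
corresponding curve on the boundary of the core of $N$ is
\begin{align*}
\arg x=\pm k\pi s/l-{\rm Im}\,h(s),\qquad 0\leq s\leq l.
\end{align*}
It runs once along $K_0/\{\pm1\}$. Increasing $k$ by $2$ adds one
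meridian. Let $\lambda_0$ be the curve given by this formula for $k=1$.
With a suitable orientation of $\mu_0$, the slope is
$\lambda_0+\frac{k-1}{2}\mu_0$. The other cusps are obtained by applying
$a$. This proves 1.

The slopes tend to infinity on every cusp. By Lemma \ref{cusped} and the
hyperbolic Dehn surgery theorem (\cite{ThurstonNotes}), $X_k/\Z_k$ is
hyperbolic for large $k$, and its volume tends to $q\,v_{p/q}$. Thus its
$k$-fold cover $X_k$ is hyperbolic, and the first limit in 2 follows.

By (\ref{sheet}), the volume of piece (i) is $k(\Vol(B)/2+o(1))$. The
other pieces have total volume $O(1)$. The passage from $X_k^\circ$ to
$X_k$ multiplies the volume by $1+o(1)$. This gives the second limit.
\end{proof}

\subsection{Further properties}

\begin{proof}[Proof of Theorem \ref{properties}]
We begin with 2. As $k\to\infty$, every point and tangent plane of
$e^{i\theta}(B- K)$, or of the interior of $H_j$, is a limit of points
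and tangent planes of $X_k$. Since $M$ spans $\R^8$, so does $X_k$ for
large $k$.

Suppose that constant 2-forms of norm one vanish on the cones over $X_k$
along a sequence $k\to\infty$. A limit $\omega\neq0$ vanishes on every
$e^{i\theta}\R^4$ and on the linear span of every $P_j$. The first
condition says that $\omega$ vanishes on $\R^4$ and $i\R^4$, and that
$S(b,b')=\omega(b,ib')$ is symmetric on $\R^4$. The second says that $S$
vanishes on the plane spanned by each $K_j$.

Identify $\R^4$ with $\C^2$ so that
$a(\zeta_1,\zeta_2)=(\epsilon\zeta_1,\epsilon^p\zeta_2)$, where
$\epsilon=e^{2\pi i/q}$. Write the quadratic form of $S$ as
\begin{align*}
{\rm Re}(A_1\zeta_1^2+A_2\zeta_2^2+A_3\zeta_1\zeta_2
+A_4\zeta_1\overline\zeta_2)+A_5|\zeta_1|^2+A_6|\zeta_2|^2.
\end{align*}
It vanishes at $(\epsilon^js_1,\epsilon^{pj}s_2)$ for all $j$ and all
real $s_1,s_2$. The coefficients of $s_1^2$, $s_2^2$ and $s_1s_2$ involve
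the characters of $\Z/q$ with frequencies
\begin{align*}
\{0,\pm2\},\qquad\{0,\pm2p\},\qquad\{\pm(1+p),\pm(1-p)\},
\end{align*}
respectively. By (\ref{pq}), the frequencies in each set are distinct
modulo $q$. Hence all $A_n$ vanish, and $\omega=0$. This contradiction
proves 2.

Next, we prove 1. A closed hyperbolic 3-manifold is not Seifert fibered,
so it has no foliation by circles (\cite{Epstein}). It also admits no
nontrivial circle action (\cite{CR}). The stabilizer of $X_k$ is a
compact group of linear maps, so its identity component fixes $X_k$
pointwise. By 2, that component is trivial.

Finally, we prove 3. Set $Y_k=X_k/\Z_k$. Then
\begin{align*}
H_1(X_k;\C)=\bigoplus_{\zeta^k=1}H_1(Y_k;\C_\zeta),
\end{align*}
where $\C_\zeta$ is the local system given by a character of $\Z_k$. The
meridians form a basis of $H_1(N;\C)$. In this basis, the matrix of the
filling relations is $\frac{k-1}{2}$ times the identity plus a fixed
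matrix. So the summand with $\zeta=1$ vanishes for large $k$.

Let $\zeta\neq1$. The natural maps
\begin{align*}
H_1(B- K;\C_\zeta)\to H_1(N;\C_\zeta)\to H_1(Y_k;\C_\zeta)
\end{align*}
are surjective. The first comes from a finite covering, and the second
from attaching cells of dimension at least two. Orient $K$ so that
$\Theta$ has degree one on every meridian. The local system on $B- K$
then sends every meridian to $\zeta$. Hence $H_1(B- K;\C_\zeta)=0$ unless
$\zeta$ is a root of the one-variable Alexander polynomial $\Delta_K$.

We claim that $\Delta_K\neq0$. By \cite{Hoste}, the coefficient of
$z^{q-1}$ in the Conway polynomial of $K$ is, up to sign,
\begin{align*}
\sum_T\ \prod_{\{j,j'\}\in T}{\rm lk}(K_j,K_{j'}),
\end{align*}
where $T$ runs over the trees with vertex set $\Z/q$. Disjoint great
circles have linking number $\pm1$, and there are $q^{q-2}$ such trees.
The sum is therefore odd, which proves the claim. If $k$ is a prime
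larger than $\deg\Delta_K+1$, no primitive $k$-th root of unity is a root
of $\Delta_K$. Thus $H_1(X_k;\C)=0$.
\end{proof}

\end{document}
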